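# Beyond endoscopy in large rank: the size of the functorial spectrum of $GL_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a curve of genus $g\ge3$ over a finite field with an odd number $q$ of elements. We sort the everywhere unramified cuspidal representations of $GL_n$ by the group from which they come by functoriality, for all $n$ above an absolute constant and uniformly in $X$. The transfers make up at most roughly the square root of the spectrum. For even $n$ we count them asymptotically and show that almost all of them are symplectic. This evaluates the sum of the orders of the poles of $L(s,\pi,r)$, considered by Langlands, simultaneously for all representations $r$ of $PGL_n$.

**Résumé.** Soit $X$ une courbe de genre $g\ge 3$ sur un corps fini de cardinal impair. En grand rang pair, nous comptons, uniformément en $X$, les représentations cuspidales partout non ramifiées de $GL_n$ qui sont des transferts fonctoriels. Nous en tirons une formule asymptotique pour la somme des ordres des pôles des fonctions $L(s,\pi,r)$.

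## Introduction

### 0.1. The program of Frenkel, Langlands and Ngô

The Hitchin–Frenkel–Ngô fibration parametrizes bundles together with a Hecke modification to themselves. Bouthier [Bt] and Wang [Wa] studied its geometric stabilization, which separates the endoscopic terms of the trace formula.

The fibration was introduced in [FN] with a wider aim, that of [La] and [FLN]: to separate the contributions of *all* functorial transfers. For a representation $r$ of the dual group, let $m_\pi(r)$ be the order of the pole of $L(s,\pi,r)$ at $s=1$. Langlands proposed to weight the cuspidal spectrum by $m_\pi(r)$ and to recognize the spectra of smaller groups in the result. The basic quantity is thus
$$\sum_{\pi\ \mathrm{cuspidal}} m_\pi(r).$$

For $GL_2$, the method was carried out by Altuğ for the standard representation [Al] and by Venkatesh for the symmetric square [Ve]. Over function fields, L. Lafforgue's correspondence [L2] says which group each $\pi$ comes from, but not how often each group occurs. The total number of unramified $\pi$ was computed by Drinfeld [Dr] and Yu [Yu]. Over $\mathbb Q$, Kala [Ka] estimated the density of the self-dual representations by means of automorphic descent. I know of no earlier evaluation of the above sum for general $r$ in higher rank.

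### 0.2. The main theorem

Let $X$ be a smooth projective geometrically connected curve of genus $g\ge3$ over $\mathbb F_q$, with $q$ odd. Let $\zeta$ be its zeta function, and put
$$h=|\mathrm{Pic}^0(X)|,\qquad Q=q^{g-1},\qquad d_n=n(n+1)/2.$$
Put $v_n=Q^{d_n}\zeta(2)\zeta(4)\cdots\zeta(n)$ for even $n$, and $v_n=0$ for odd $n$.

Let $\mathcal C_n$ be the set of everywhere unramified cuspidal representations of $GL_n$ over $\mathbb F_q(X)$, modulo twists by the characters $u^{\deg}$. By [L2], each $\pi$ corresponds to an irreducible $\ell$-adic local system $\rho_\pi$. Let $G_\pi$ be the derived group of the identity component of the Zariski closure of its monodromy. We call $\pi$ *primitive* if $G_\pi=SL_n$. Otherwise its parameter factors through a smaller group.

**Theorem 1.** *There is an absolute constant $n_0$ such that, for every such $X$ and every $n\ge n_0$, the following hold with absolute implied constants.*

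1. *The number of primitive $\pi\in\mathcal C_n$ is $h\,Q^{n^2-1}\zeta(2)\zeta(3)\cdots\zeta(n)\,(1+O(Q^{-n/20}))$.*
2. *If $n$ is even, the number of $\pi\in\mathcal C_n$ with $G_\pi$ conjugate to $Sp_n$ is $h\,v_n\,(1+O(Q^{-n/20}))$.*
3. *The number of all other $\pi\in\mathcal C_n$ is $O(Q^{d_n-n/20})$.*

The errors tend to zero as soon as one of $n$, $g$, $q$ tends to infinity. In particular, every such curve carries local systems with geometric monodromy of type $Sp_n$ for all even $n$ above an absolute constant.

### 0.3. Langlands' sum

**Theorem 2.** *Let $n\ge n_0$ be even, and let $r$ be an algebraic representation of $PGL_n$ with no nonzero invariant vector. Then*
$$\sum_{\pi\in\mathcal C_n}m_\pi(r)=h\,v_n\left(\dim r^{Sp_n}+O(Q^{-n/20}\dim r)\right).$$

The mass of the groupoid of $SO_{n+1}$-bundles on $X$ is $2v_n$, and $Sp_n$ is the dual group of $SO_{n+1}$. So the main term has the form predicted by the program: a multiplicity in $r$ times the volume term of the trace formula of a smaller group.

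These theorems fall short of the final aim of the program. They construct no new transfer, they concern the unit test function, and their proof uses [L2]. For odd $n$ we obtain only an upper bound for the number of transfers.

### 0.4. What differs from the endoscopic case

We do not stabilize the trace formula, and we use no fundamental lemma. The difficulty is to make the estimates uniform in the rank, which we do in three ways.

First, we work in a finite-dimensional space of functions on truncated bundles, which splits exactly according to cuspidal support. Each Eisenstein summand has small dimension, so its contribution need not be computed.

Second, the trace of duality on this space gives an upper bound for the symplectic and orthogonal representations together.

Third, we follow Langlands and average the Hecke operator for $\Lambda^2$ over places. The geometric side counts points of a twisted Hitchin–Frenkel–Ngô stack. All its terms are nonnegative, so we may keep only the alternating forms. The resulting lower bound for the symplectic representations meets the upper bound.

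The truncation comes from Harder [Ha] and L. Lafforgue [L1], and the description of Eisenstein series by products of functions from Kapranov [Kap]. Chenevier and Clozel [CC] used the dominance of the alternating form in a twisted trace formula, in the weight aspect. The group theory follows Dynkin and Aschbacher [As].

Section 1 counts bundles. Section 2 establishes the trace formula. Section 3 bounds the nonclassical monodromy groups. Section 4 computes the two twisted traces and proves the theorems.

**Conventions.** All implied constants are absolute, and "$n$ large" means above an absolute constant. By Weil's bounds, $q$, $2^g$, $h$ and $\prod_{j\ge2}\zeta(j)$ lie between $1$ and $Q^{O(1)}$.

For a composition $n=n_1+\dots+n_k$, put $\Pi=\sum_{i<j}n_in_j$. Then
$$n^2=\sum n_i^2+2\Pi,\qquad d_n=\sum d_{n_i}+\Pi,\qquad \Pi\ge (k-1)n/2. \tag{1}$$
There are at most $n^k=Q^{O(k\log n)}$ compositions with $k$ parts. For fixed $c>0$ and large $n$, we have
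$$\sum_{k\ge2}Q^{-c(k-1)n+O(k\log n)}\le Q^{-cn+O(\log n)}. \tag{2}$$

## 1. Counting bundles

### 1.1. Mass formulas

The mass of a groupoid is $\sum 1/|\mathrm{Aut}|$. We use the following consequences of the known Tamagawa numbers of the classical groups [We], [Ha]. Here $M$ is any line bundle.

- The bundles of rank $r$ and given degree have mass $\frac h{q-1}Q^{r^2-1}\zeta(2)\cdots\zeta(r)$.
- The bundles of rank $r$ with a nondegenerate alternating $M$-valued form have mass $v_r$.
- For $r\ge3$, those with a nondegenerate symmetric $M$-valued form have mass at most $Q^{d_r-r+O(1)}$. (There are at most $2^{2g+1}$ discriminants.)

Below, "stable" refers to subbundles defined over $\mathbb F_q$.

**Lemma 1.1.** *In rank $r$ and given degree there are at most $Q^{r^2+O(1)}$ stable bundles. At most $Q^{r^2/2+O(1)}$ of them are not geometrically stable.*

*Proof.* A geometrically stable bundle has $q-1$ automorphisms, so the mass formula bounds their number. Any other stable bundle has endomorphism field $\mathbb F_{q^j}$ with $2\le j\le r$. It is the direct image of a geometrically stable bundle of rank $r/j$ on $X\otimes\mathbb F_{q^j}$. There are at most $Q^{r^2/j+O(j)}$ of those. Sum over $j$. ∎

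**Lemma 1.2.** *For large $n$, the non-semistable bundles of rank $n$ and given degree have mass at most $Q^{n^2-n+O(\log n)}$. The non-semistable bundles with a nondegenerate alternating $M$-valued form have mass at most $Q^{d_n-n+O(\log n)}$.*

*Proof.* Such a bundle has a destabilizing subbundle, which can be taken isotropic in the second case. This is a reduction to a maximal parabolic subgroup $LU$ for which the bundle $\mathfrak u=\mathrm{Lie}\,U$ has positive degree.

The parabolic bundles with given Levi quotient have relative mass $q^{-\chi(\mathfrak u)}=Q^{\dim U}q^{-\deg\mathfrak u}$. The Levi quotients of given degree have mass at most $Q^{\dim L+O(1)}$. Now sum over the degree and over the parabolic subgroup. We have $\dim U\ge n-1$, and $\dim L+2\dim U$ is $n^2$ or $d_n$. ∎

### 1.2. Bounded bundles

**Definition.** A bundle of rank $n$ and degree $e$ is *bounded* if each subbundle of rank $r$ has degree at most $re/n+T(r)$, where $T(r)=g\,r(n-r)$. We write $B_n^e$ for the set of isomorphism classes of bounded bundles.

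All Harder–Narasimhan slopes of a bounded bundle lie within $gn$ of $e/n$.

**Lemma 1.3.** *Let $A,A'$ be semistable, with $\mu=\mu(A')-\mu(A)\ge0$. If $H$ is a direct summand of $\mathcal Hom(A,A')$ of slope $\mu$, then $|H^1(X,H)|\le Q^{\frac32\mathrm{rk}H}$.*

*Proof.* Over $\overline{\mathbb F}_q$, let $D$ be an effective divisor of degree $\lfloor\mu\rfloor+1$. Semistability gives $\mathrm{Hom}(A,A'(-D))=0$. Hence $h^0(H)\le(\mu+1)\,\mathrm{rk}H$, and Riemann–Roch gives $h^1(H)\le g\,\mathrm{rk}H$. Finally $q^g\le Q^{3/2}$, because $g\ge3$. ∎

**Proposition 1.4.** *For all $n$ and $e$, we have $|B_n^e|\le Q^{n^2+O(1)}$. For large $n$,*
$$|B_n^e|=h\,Q^{n^2-1}\zeta(2)\cdots\zeta(n)+O(Q^{n^2-n/5}).$$

*Proof.* Filter a bounded bundle with stable quotients of nonincreasing slopes and of ranks $n_1,\dots,n_k$. Each quotient has $O(gn^2)$ possible degrees. By Lemmas 1.1 and 1.3, the number of bundles with these ranks is at most
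$$Q^{\sum n_i^2+\frac32\Pi+O(k\log 2n)}=Q^{n^2-\Pi/2+O(k\log 2n)}.$$
For large $n$, the terms with $k\ge2$ contribute $O(Q^{n^2-n/5})$, by (1) and (2). For bounded $n$ they contribute $Q^{O(1)}$. With Lemma 1.1, this proves the first assertion.

It also shows that all but $O(Q^{n^2-n/5})$ bounded bundles are geometrically stable. Every semistable bundle is bounded, so the mass formula and Lemma 1.2 give the second assertion. ∎

### 1.3. Self-dual bundles

Put
$$M=\Omega^{n-1},\qquad E^*=E^\vee\otimes M,\qquad \mu_0=\tfrac12\deg M,\qquad e_0=n\mu_0,$$
where $\Omega$ is the canonical bundle.

**Proposition 1.5.** *The number of $E\in B_n^{e_0}$ with $E\simeq E^*$ is at most $Q^{d_n+O(1)}$. For large $n$, it is at most $v_n+O(Q^{d_n-n/9})$.*

*Proof.* We begin with stable self-dual bundles of any rank $s$, keeping the same $M$. A geometrically stable one has $q-1$ isomorphisms to its dual, all symmetric or all alternating. It therefore contributes exactly $1$ to one of the masses of §1.1. With Lemma 1.1, this shows that there are at most
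$$v_s+Q^{s^2/2+O(1)} \tag{3}$$
stable self-dual bundles of rank $s$. Each carries at most two isometry classes of forms of each sign, since its endomorphism ring is a finite field.

Now let $E$ be any self-dual bundle. An indecomposable self-dual bundle has a local endomorphism ring. So if $\beta$ is an isomorphism to its dual, one of $(\beta\pm\beta^t)/2$ is invertible. The other indecomposable summands of $E$ come in dual pairs. Thus $E=E_+\oplus E_-$, where $E_+$ has a nondegenerate symmetric form and $E_-$ a nondegenerate alternating one.

We reduce each $E_\pm$ as follows. Suppose that the current bundle has an isotropic stable subbundle $S$ of maximal slope. This is automatic if the maximal slope exceeds $\mu_0$. Then replace the bundle by $S^\perp/S$. When the process stops, the bundle is semistable, and each stable subbundle of slope $\mu_0$ is nondegenerate. It is therefore an orthogonal sum of stable bundles.

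Consider one step, starting in rank $N$, with $\mathrm{rk}\,S=r$. The unipotent radical of the stabilizer of $S$ is a central extension of $\mathcal Hom(S^\perp/S,S)$ by $\mathrm{Sym}^2S\otimes M^{-1}$ or $\Lambda^2S\ot\!M^{-1}$, where $\ot$ denotes $\otimes$. All slopes of $S^\perp/S$ are at most $\mu(S)$. By Lemma 1.3, the number of ways to undo the step, given $S$ and $S^\perp/S$, is at most
$$Q^{\frac32(r(N-2r)+d_r)}.$$

Let $r_1,\dots,r_a$ be the ranks of all the isotropic bundles removed. Let $s_1,\dots,s_b$ be the ranks of the final stable summands. Put $s=\sum s_j$ and $k=2a+b$. Define $u$ by
$$d_n=\sum r_i^2+d_s+2u.$$
Since $d_N=r^2+d_{N-2r}+2(r(N-2r)+d_r)$, the sum of the numbers $r(N-2r)+d_r$ over all steps is at most $u$.

So the number of bounded $E$ with these ranks is at most $Q^{\alpha+O(k\log 2n)}$, where
$$\alpha=\sum r_i^2+\sum d_{s_j}+\tfrac32u=d_n-\tfrac12u-\sum_{i<j}s_is_j.$$
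For the composition of $n$ formed by the $s_j$ and two copies of each $r_i$, we have $\Pi\le2u+\sum_{i<j}s_is_j$. Hence $\alpha\le d_n-(k-1)n/8$.

The terms with $k\ge2$ are now bounded by (2). The term with $k=1$ is bounded by (3). ∎

## 2. A truncated trace formula

### 2.1. Constant terms

Let $V^e$ be the space of finitely supported functions on bundles of rank $n$ and degree $e$, with scalar product $\sum f\bar f'/|\mathrm{Aut}|$. The constant term $f(E_1,E_2)$ of a function $f$ is its average over the extensions of $E_2$ by $E_1$.

**Lemma 2.1.** *An arbitrary function $f$ on bundles of rank $n$ and degree $e$ is supported on $B_n^e$ if and only if $f(E_1,E_2)=0$ whenever $E_1$ has rank $r$ and degree greater than $re/n+T(r)$.*

*Proof.* The condition is clearly necessary. Conversely, let $E$ be unbounded, with Harder–Narasimhan polygon $p$. Choose $r$ maximizing $p(r)-re/n-T(r)$; the maximum is positive. The slope of $T$ drops by $2g$ at $r$, so that of $p$ drops by at least $2g$.

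For the corresponding subbundle $E_1$, Serre duality gives $\mathrm{Ext}^1(E/E_1,E_1)=0$. Thus $f(E)=f(E_1,E/E_1)=0$. ∎

In particular, cusp forms are supported on bounded bundles.

### 2.2. Decomposition by cuspidal support

Define the associative product
$$(f_1*f_2)(E)=\sum_{E_1\subset E}f_1(E_1)f_2(E/E_1).$$
Choose a unitary representative of each $\pi$. Let $\varphi_\pi$ be its spherical vector, and $\varphi_\pi^e$ the restriction of this vector to degree $e$.

Let $\sigma=\{\pi_1,\dots,\pi_k\}$ be a multiset with $\pi_i\in\mathcal C_{n_i}$ and $\sum n_i=n$. Let $V_\sigma^e$ be the span of the products of the $\varphi_{\pi_i}^{e_i}$, taken in any order, with $\sum e_i=e$. These are the pseudo-Eisenstein series, and distinct $V^e_\sigma$ are orthogonal [MW2, II.2].

Together they span $V^e$. Indeed, by induction on $n$, an arbitrary function orthogonal to all those with $k\ge2$ has zero constant terms. It is then a cusp form, so it vanishes if it is also orthogonal to all the $\varphi_\pi^e$.

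Let $W^e\subset V^e$ be the space of functions supported on $B_n^e$, and put $W^e_\sigma=W^e\cap V^e_\sigma$.

**Proposition 2.2.** *We have $W^e=\bigoplus_\sigma W^e_\sigma$. If $\sigma$ has $k\ge2$ elements, then $\dim W^e_\sigma\le Q^{O(k\log n)}$.*

*Proof.* By Lemma 2.1, $W^e$ is the orthogonal of the products $f_1*f_2$ in which $f_1$ has rank $r$ and degree greater than $re/n+T(r)$. We may take $f_1,f_2$ with definite cuspidal supports, and then their product lies in a single $V^e_\sigma$. This proves the first assertion.

For each ordering $w$ of the $\pi_i$, consider the Eisenstein series in degree $e$,
$$\mathcal E_w(u)=\sum_{e_1+\dots+e_k=e}c_w(e_\bullet)\,u_1^{e_1}\cdots u_k^{e_k}\ \varphi_{\pi_{w(1)}}^{e_{w(1)}}*\cdots*\varphi_{\pi_{w(k)}}^{e_{w(k)}}.$$
Here $c_w>0$ is the usual normalizing factor, given by the square root of the modulus character. We use these standard facts [MW2, II.1 and IV.1].

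- The series converges for $|u_{w(1)}|\gg\dots\gg|u_{w(k)}|$, and its value at each bundle is rational in $u$.
- Its poles are bounded by those of the intertwining operators.
- On spherical vectors, these operators are products, over pairs $i,j$, of quotients of two Rankin–Selberg $L$-functions in $u_i/u_j$, up to constants and $\varepsilon$-factors. They relate the $\mathcal E_w$ by functional equations.

Each of these $L$- and $\varepsilon$-factors is a rational function of degree $O(gn_in_j)$. Hence $\mathcal E_w=R_w\mathcal E_{\rm id}$, where $R_w\ne0$ is rational of degree $O(gn^2)$ in each variable. There is also a polynomial $D\ne0$, with the same bound on its degrees, such that $D\mathcal E_{\rm id}$ is a Laurent polynomial at each bundle.

For $f\in W^e_\sigma$, put $P_f=D\langle\mathcal E_{\rm id},f\rangle$. If $P_f=0$, then $f$ is orthogonal to every coefficient of every $\mathcal E_w$, so $f=0$.

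If $w$ puts $i$ first, only exponents $e_i\le n_ie/n+T(n_i)$ occur in $\langle\mathcal E_w,f\rangle$. This bounds the order of $P_f$ at $u_i=\infty$. If $w$ puts $i$ last, only exponents $e_i\ge n_ie/n-T(n_i)$ occur, which bounds the order at $u_i=0$. So the exponents of $u_i$ in $P_f$ lie in an interval of length $O(gn^2)$ independent of $f$. The dimension bound follows. ∎

### 2.3. The formula

**Proposition 2.3.** *Let $\tau$ be a permutation of the cuspidal supports. Let $A$ be an operator on $V^e$ which maps each $V_\sigma^e$ to $V_{\tau\sigma}^e$ with norm at most $N_\sigma$. Then*
$$\sum_{E\in B_n^e}(A\mathbf 1_E)(E)=\sum_{\pi\in\mathcal C_n,\ \tau\pi=\pi}\mathrm{tr}(A|V^e_\pi)+O\Big(\sum_{\tau\sigma=\sigma,\ k\ge2}N_\sigma Q^{O(k\log n)}\Big).$$

*Proof.* Compute the trace of the compression of $A$ to $W^e$ in two ways: in the basis $\mathbf 1_E$, and in orthonormal bases of the $W^e_\sigma$. Note that $W^e_\pi=V^e_\pi$, by Lemma 2.1. ∎

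The first Whittaker coefficient of a function in degree $e_0$ is its average over the successive extensions of $\Omega^{n-1},\dots,\Omega,\mathcal O$, against a nontrivial additive character of the sum of the $n-1$ classes in $H^1(X,\Omega)$. It is nonzero on $\varphi_\pi$ [Sha], [Shi]. We normalize it to be $1$. In particular, each $V_\pi^{e_0}$ is a line.

**Corollary 2.4.** *We have $|\mathcal C_n|\le Q^{n^2+O(1)}$ for all $n$. For large $n$,*
$$|\mathcal C_n|=h\,Q^{n^2-1}\zeta(2)\cdots\zeta(n)+O(Q^{n^2-n/5}).$$

*Proof.* The first assertion follows from $|\mathcal C_n|\le|B_n^{e_0}|$. It bounds the number of $\sigma$ with given ranks by $Q^{n^2-2\Pi+O(k)}$. Apply Proposition 2.3 to the identity, and use (2) and Proposition 1.4. ∎

## 3. Nonclassical monodromy

The preceding bounds apply to every connected étale cover $Y\to X$ of degree $k$, viewed over its own field of constants. The number $Q$ is then replaced by $Q^k$.

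The group $\pi_1(X)$ has $2g+1$ topological generators. So there are at most $Q^{O(k\log 2k)}$ such covers.

**Lemma 3.1.** *Up to conjugacy, there are at most $r\,Q^{k(r^2+O(1))}$ irreducible continuous homomorphisms $\pi_1(Y)\to PGL_r(\overline{\mathbb Q}_\ell)$.*

*Proof.* It suffices to treat $Y=X$. Let $F$ be its function field. By Tate's theorem that $H^2(\mathrm{Gal}_F,\mathbb Q/\mathbb Z)=0$, such a homomorphism lifts to an almost everywhere unramified linear representation of $\mathrm{Gal}_F$ with determinant of finite order (see [Con, §5]). Inertia acts by scalars.

By [L2], the corresponding cuspidal representation has a vector on which $\prod_xGL_r(\mathcal O_x)$ acts through $\nu\circ\det$, for some character $\nu$ of $\prod_x\mathcal O_x^\times$. Twisting by idele class characters changes $\nu$ arbitrarily, subject to keeping its restriction to $\mathbb F_q^\times$. So we need consider only $q-1$ characters $\nu$.

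A function of this type is determined by one value for each bundle. If it is cuspidal, it vanishes on unbounded bundles: the proof of Lemma 2.1 applies, because $\nu\circ\det$ is trivial on unipotent elements.

Forms that are inequivalent modulo the twists $u^{\deg}$ have orthogonal restrictions to each degree. Each form is nonzero in at least one of any $r$ consecutive degrees. The number sought is therefore at most $(q-1)\sum_{0\le e<r}|B_r^e|$, and Proposition 1.4 applies. ∎

**Proposition 3.2.** *For large $n$, at most $Q^{n^2/2+O(1)}$ elements $\pi\in\mathcal C_n$ have $G_\pi$ conjugate to none of $SL_n$, $Sp_n$, $SO_n$.*

*Proof.* Twist $\rho_\pi$ so that its determinant has finite order. Let $\Gamma$ be the Zariski closure of its image in $PGL_n$. A projective representation comes from at most $h$ elements of $\mathcal C_n$.

*Induced representations.* By Corollary 2.4, at most $Q^{n^2/k+O(k\log 2k)}$ of the $\rho_\pi$ are induced from a cover of degree $k$. Summing over $2\le k\le n$ gives $Q^{n^2/2+O(1)}$.

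From now on, assume that $\rho_\pi$ is not induced. Let $N$ be a minimal nontrivial closed normal subgroup of $\Gamma$. By Clifford's theorem, its inverse image in $GL_n$ acts isotypically.

*Tensor products.* Suppose that this action is reducible. Then $\rho_\pi$ is projectively a tensor product of irreducible projective representations of dimensions $a,b\ge2$, with $ab=n$. Lemma 3.1 bounds this case by $Q^{n^2/4+O(\log n)}$.

Otherwise $N$ is irreducible. By minimality, $N=S^j$, where $S$ is a finite simple group (possibly cyclic) or an adjoint simple algebraic group.

*Finite $S$.* The normalizer of $N$ in $PGL_n$ is finite. It is primitive as a linear group, since it contains $\Gamma$. For large $n$, its order is therefore at most $(n+1)!$ [Co].

There are $e^{O(n\log n)}$ choices for $N$ up to conjugacy. For nonabelian $S$, this follows from two consequences of the classification: there are at most two simple groups of each order, and the Schur multiplier of $S$ has order at most $|S|$. For abelian $S$, we have $|N|=n^2$, and the multiplier of $N$ has order $e^{O(\log^2n)}$.

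Choosing the images of $2g+1$ generators in the normalizer gives $Q^{O(n\log n)}$ possibilities in all.

*Algebraic $S$.* Suppose that $j=1$ and that $S$ is classical, acting by its standard representation or its dual. Then $G_\pi$ is one of the three excluded groups.

In every other case, $S$ has a faithful irreducible projective representation of dimension $r=O(\sqrt n)$. For $j\ge2$, take a tensor factor. For $j=1$, this is clear if $S$ has bounded rank. In large rank it holds because every nonstandard nontrivial irreducible representation of a classical group has dimension $\gg(\mathrm{rk}\,S)^2$.

Counting highest weights gives $e^{O(n\log n)}$ choices for $N\subset PGL_n$. Let $Y$ correspond to the subgroup of $\pi_1(X)$ that preserves the first factor $S$ and acts on it by inner automorphisms. Its degree is at most $6j=O(\log n)$. We obtain a homomorphism $\pi_1(Y)\to S$ with dense image.

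The conjugates of this homomorphism determine the map to $S^j$ on a normal open subgroup, up to $\mathrm{Aut}(S^j)$. By density, they then determine the whole map $\pi_1(X)\to\Gamma\subset\mathrm{Aut}(S^j)$. Lemma 3.1, applied on $Y$ in dimension $r$, bounds this case by $Q^{O(n\log n)}$. ∎

## 4. The twisted traces

### 4.1. Duality

Choose $h$ unitary characters $\chi$ of $\mathrm{Pic}(X)$ extending the $h$ characters of $\mathrm{Pic}^0(X)$. Put $\delta=\Omega^{n(n-1)/2}$, and define a unitary operator by
$$(\theta_\chi f)(E)=\chi(\det E\otimes\delta^{-1})\,f(E^*).$$
It acts on cuspidal supports through the involution $\tau_\chi:\pi\mapsto\pi^\vee\otimes\chi^{-1}$.

It also preserves the first Whittaker coefficient. Indeed, duality reverses a flag with quotients $\Omega^{n-1},\dots,\mathcal O$ and negates its extension classes, and alternating signs on the quotients undo this negation. Thus
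$$\theta_\chi\varphi_\pi=\varphi_{\pi^\vee\otimes\chi^{-1}}.$$
A class fixed by $\tau_\chi$ has a unitary representative with $\pi\simeq\pi^\vee\otimes\chi^{-1}$. We always use such a representative.

Let $S_r(\chi)$ be the number of fixed points of $\tau_\chi$ in $\mathcal C_r$.

**Lemma 4.1.** *We have $S_r(\chi)\le Q^{d_r+O(1)}$ for all $r$. The number of $\tau_\chi$-fixed cuspidal supports of rank $n$ with $k\ge2$ elements is at most $Q^{d_n-(k-1)n/4+O(k\log n)}$.*

*Proof.* Let $a_n$ be the maximum of $1$ and the numbers $S_r(\chi)Q^{-d_r}$ for $r<n$.

Consider fixed supports with ranks $n_1\ge\dots\ge n_k$. Choose $\pi_2,\dots,\pi_k$ freely. Then $\pi_1$ is either fixed or the image of one of them. This gives at most
$$a_n\,Q^{d_{n_1}+\sum_{i\ge2}n_i^2+O(k)}$$
possibilities. Since $\sum_{i\ge2}n_i^2\le n_1(n-n_1)\le\Pi$, we have
$$d_{n_1}+\sum_{i\ge2}n_i^2\le\sum_i d_{n_i}+\tfrac12\sum_{i\ge2}n_i^2\le d_n-\tfrac12\Pi.$$
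The second assertion therefore holds with an extra factor $a_n$.

Apply Proposition 2.3 to $\theta_\chi$ on $V^{e_0}$. Only self-dual bundles contribute to the left side. By Proposition 1.5 and (2), for large $n$,
$$S_n(\chi)Q^{-d_n}\le Q^{O(1)}+a_n/2.$$
For bounded $n$, Corollary 2.4 gives $S_n(\chi)\le Q^{O(1)}$. By induction, $a_n\le Q^{O(1)}$ for all $n$. ∎

Let $N_{Sp}$ and $N_{SO}$ count the $\pi\in\mathcal C_n$ with $G_\pi$ conjugate to $Sp_n$ and to $SO_n$ respectively.

Each such $\pi$ is fixed by exactly one $\tau_\chi$. There is at least one because the monodromy consists of similitudes. There is at most one by Schur's lemma for the perfect irreducible group $G_\pi$. For $n\ge3$, no primitive $\pi$ is fixed.

**Proposition 4.2.** *For large $n$, we have $N_{Sp}+N_{SO}\le h\,v_n+O(Q^{d_n-n/10})$.*

*Proof.* Propositions 2.3 and 1.5, together with Lemma 4.1, give
$$S_n(\chi)\le v_n+O(Q^{d_n-n/9}).$$
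Sum over $\chi$. ∎

### 4.2. The exterior square

Let $n$ be large and even. Put $m=(g-1)\lfloor n/8\rfloor$. Let $x$ be a place of degree $m$, so that its residue field $k(x)$ has $q_x=Q^{\lfloor n/8\rfloor}$ elements. Define
$$(T_xf)(E)=q_x^{-(n-2)}\sum_{E'\subset E,\ E/E'\simeq k(x)^2}f(E').$$
The eigenvalue of $T_x$ on $\varphi_\pi$ is $\mathrm{tr}\,\Lambda^2t_x(\pi)$, where $t_x(\pi)$ is the Satake parameter.

We need the norm of $T_x$ on $V^e_\sigma$, for $\sigma=\{\pi_1,\dots,\pi_k\}$. By the classification of the residual spectrum [MW1], the $L^2$-spectrum with this cuspidal support has parameters $\boxplus\,\pi_i|\cdot|^{s_i}$ with $|\mathrm{Re}\,s_i|\le(k-1)/2$. The $\pi_i$ are tempered [L2]. Hence
$$\|T_x|_{V^e_\sigma}\|\le n^2q_x^{k-1}\le n^2Q^{(k-1)n/8}. \tag{4}$$

**Proposition 4.3.** *For every place $x$ of degree $m$,*
$$\mathrm{Re}\sum_\chi\ \sum_{\substack{\tau_\chi\pi=\pi\\ \varphi_\pi^{e_0-m}\ne0}}\chi(x)\,\mathrm{tr}\,\Lambda^2t_x(\pi)\ \ge\ h\,v_n-O(Q^{d_n-n/9}).$$

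*Proof.* The operator $\chi(x)\theta_\chi T_x$ preserves $V^{e_0-m}$. Apply Proposition 2.3 to it and sum over $\chi$. The cuspidal terms give the sum in the statement. By Lemma 4.1, (4) and (2), the other spectral terms give $O(Q^{d_n-n/9})$.

By orthogonality of the characters of $\mathrm{Pic}^0(X)$, the geometric side is $h\,q_x^{-(n-2)}$ times the mass of the groupoid of pairs $(E,\phi)$ such that
$$E\in B_n^{e_0-m},\qquad \det E\simeq\delta(-x),\qquad \phi:E\hookrightarrow E^*,\qquad \mathrm{coker}\,\phi\simeq k(x)^2.$$
These are points of the Hitchin–Frenkel–Ngô stack twisted by duality, for the second fundamental coweight at $x$.

We now construct many such pairs. Let $E^+$ be a semistable bundle with a nondegenerate alternating $M$-valued form. Let $E\subset E^+$ have quotient $k(x)$, and let $\phi$ be the restriction of the form. The conditions are satisfied for the following reasons.

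- The Pfaffian gives $\det E^+\simeq\delta$, so $\det E\simeq\delta(-x)$.
- The cokernel of $\phi$ has length two at $x$. An alternating form on a space of even dimension has even corank, so this cokernel is $k(x)^2$.
- A subbundle of $E$ of rank $r$ has degree at most $r\mu_0=r(e_0-m)/n+rm/n$. Since $m\le gn$, the bundle $E$ is bounded.

Each $E^+$ gives $(q_x^n-1)/(q_x-1)$ subsheaves $E$. Each $(E,\phi)$ comes from at most $q_x+1$ intermediate sheaves $E\subset E^+\subset E^*$. The quotient of these two numbers is at least $q_x^{n-2}$.

So the geometric side is at least $h$ times the mass of the $E^+$. By Lemma 1.2, that mass is at least $v_n-Q^{d_n-n+O(\log n)}$. ∎

### 4.3. Proof of Theorem 1

For odd $n$, Propositions 3.2 and 4.2 give assertion 3.

Let $n$ be even. We use the following consequence of Deligne's theorem [De]. Let $\mathcal F$ be a local system on $X$, pure of weight zero and of rank $R$, whose geometric invariants have dimension $t$. Then the average of its Frobenius traces over the places of degree $m$ has absolute value at most
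$$t+O(gRq^{-m/2}).$$

Take $\mathcal F=\Lambda^2\rho_\pi\otimes\chi$, which is pure by [L2]. The geometric monodromy group of $\rho_\pi$ contains $G_\pi$. Hence $t\le1$ in the symplectic case and $t=0$ in the orthogonal case. The error is at most $Q^{-n/16+O(\log n)}$.

Now average Proposition 4.3 over $x$. By Lemma 4.1, the symplectic and orthogonal terms contribute at most
$$N_{Sp}+Q^{d_n-n/16+O(\log n)}.$$
By Proposition 3.2, the other terms contribute at most $h\,n^2Q^{n^2/2+O(1)}$. Therefore
$$N_{Sp}\ge h\,v_n-O(Q^{d_n-n/20}).$$
Comparison with Proposition 4.2 gives
$$N_{Sp}=h\,v_n+O(Q^{d_n-n/20}),\qquad N_{SO}=O(Q^{d_n-n/20}).$$

Since $h\,v_n\ge Q^{d_n}$, this proves assertion 2. Together with Proposition 3.2, it proves assertion 3. For both parities, assertion 1 follows by subtraction from Corollary 2.4. ∎

### 4.4. Proof of Theorem 2

The local system $r\circ\rho_\pi$ is semisimple and pure of weight zero. By [De], $m_\pi(r)$ is the dimension of its space of $\pi_1(X)$-invariants.

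This dimension is zero if $\pi$ is primitive. It equals $\dim r^{Sp_n}$ if $G_\pi$ is conjugate to $Sp_n$, because $PSp_n$ is its own normalizer in $PGL_n$. In all cases it is at most $\dim r$. Assertions 2 and 3 of Theorem 1 now give the formula. ∎
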